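# Gibbs Dynamics for the Anderson Hartree NLS in 3d coming from a Coulomb Bose Gas at Positive Temperature

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the defocusing Hartree NLS on $\mathbb T^3$ with Coulomb interaction and spatial white noise potential at thermal equilibrium, where solutions are distributions of infinite mass. For almost every realization of the noise, we prove that the equation has a unique global flow preserving its Gibbs measure, and that its Liouville operator is essentially skew-adjoint. No dispersive estimate is used.

We then derive this flow from quantum mechanics. The Gibbs state of the Bose gas with white noise potential and uncut Coulomb interaction is asymptotic, in trace norm, to a mixture of coherent states. The multi-time correlations of bounded observables converge to those of the flow, for all times.

**A.M.S. subject classification:** 35Q55, 60H17, 81V70, 82B10

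# 1 Introduction

This paper concerns the thermal equilibrium of the formal equation

$$i\partial_tu=(-\Delta+\xi+\infty)u+\big(V*(|u|^2-\infty)\big)u,\qquad (t,x)\in\mathbb R\times\mathbb T^3. \tag{1.1}$$

Here $\xi$ is *spatial white noise*, $V$ is the *Coulomb potential*, and each $\infty$ stands for a divergent constant. The first constant belongs to the *Anderson Hamiltonian*. The second is needed because thermal data have infinite mass.

The continuum Anderson Hamiltonian was constructed in [AC15] in dimension two and in [Lab19], [GUZ20] in dimension three. For the associated NLS see [DW18], [GUZ20], [TV23] and [MZ26]. De Vecchi, Ji and Zachhuber [DJZ25] proved global well-posedness of the Anderson Hartree NLS on $\mathbb T^3$ for data of finite energy, and derived it from $N$-body dynamics for bounded $V$. Mackowiak [Mac26] treated singular interactions, including Coulomb, by the method of Knowles and Pickl. These results describe a pure condensate.

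At positive temperature the natural data are drawn from the *Gibbs measure*. The study of its invariance goes back to [LRS88], [Bou94] and [Bou96]. For the Hartree NLS on $\mathbb T^3$ without noise, with $|\hat V(k)|\lesssim\langle k\rangle^{-\beta}$, Bourgain [Bou97] proved invariance when $\beta>2$. The Coulomb case $\beta=2$ was settled by Deng, Nahmod and Yue [DNY21], who reach $\beta$ slightly below $1$. Abstract arguments give global solutions without uniqueness [AFS24]. With white noise, invariance is known for the wave equation on $\mathbb T^2$ [BDZ23].

The Hartree Gibbs measure in two and three dimensions was derived from the Bose gas, for bounded interactions, in [LNR21] and [FKSS22]. See [NZZ26b] for singular interactions in dimension two. Time-dependent correlations were obtained in dimension one in [FKSS19], and recently in dimensions two and three, without noise, by Nam, Zhu and Zhu [NZZ26a].

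To our knowledge, neither the Gibbs dynamics nor its derivation was known for (1.1). There are three obstacles.

- The data have regularity $-\frac12-$. The Strichartz estimates of [DJZ25] lose $\frac9{20}$ of a derivative, and the lattice point counting of [Bou97], [DNY21] requires explicit eigenfunctions and eigenvalues.
- The potential $V*(|u|^2-\infty)$ has regularity $1-$, while the density to which it couples has regularity $-1-$. The Coulomb case is therefore an endpoint for any argument that does not use dispersion.
- The Coulomb self-energy is infinite, so the many-body interaction cannot be written as a sum of squares of density fluctuations.

We have two aims:

I. to construct the Gibbs flow of (1.1) and prove that it is unique;

II. to show that this flow governs the real-time dynamics of the disordered Coulomb Bose gas.

## 1.1 Description of the main results

Let $H_\xi$ be the Anderson Hamiltonian. We fix $m>0$ and put $H=H_\xi-\inf\operatorname{spec}H_\xi+m$. With $p_\tau$ the kernel of $e^{\tau\Delta}$, we consider interactions

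$$V=v_0+\int_0^\infty(p_\tau-1)\,\vartheta(\tau)\,d\tau,\qquad v_0>0,\quad 0\le\vartheta\in L^\infty. \tag{1.2}$$

The choice $\vartheta=1$ is the periodic Coulomb potential. The class also contains the Yukawa potential and the Bessel potentials of order $\beta\ge2$.

Let $\mu_0$ be the complex Gaussian measure with covariance $H^{-1}$. The Gibbs measure $\mu$ of (1.1) is constructed in Section 2.2 and is equivalent to $\mu_0$. The precise forms of the next two results are Theorems 4.2, 4.4 and 5.2.

**Theorem. (Global Gibbs Dynamics)** *For almost every $\xi$ the following holds.*

a) *The Galerkin approximations of (1.1) converge in $\mu$-probability, locally uniformly in time. The limit $\phi_t$ is a global flow of solutions of (1.1), and it preserves $\mu$.*

b) *Every random solution whose law at each time is bounded by a fixed multiple of $\mu$ is given by this flow.*

c) *The Liouville operator of (1.1) is essentially skew-adjoint in $L^2(\mu)$ on trigonometric cylinder functions.*

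For the second result let $\nu>0$ be small. On the $n$-particle sector of the bosonic Fock space, consider

$$\mathbb H_\nu=\nu\sum_{j=1}^nH_{x_j}+\nu^2\sum_{j<k}V(x_j-x_k)-\nu v_0\varrho_\nu n+c_\nu,\qquad \varrho_\nu=\operatorname{Tr}\frac{\nu}{e^{\nu H}-1}, \tag{1.3}$$

where $c_\nu$ is a constant. The state $\Gamma_\nu=e^{-\mathbb H_\nu}/\operatorname{Tr}e^{-\mathbb H_\nu}$ describes a gas with Hamiltonian $\mathbb H_\nu/\nu$ at temperature $1/\nu$. Neither $\xi$ nor $V$ is regularized, and the only counterterm is a chemical potential. Write

$$\alpha_t(A)=e^{it\mathbb H_\nu/\nu}Ae^{-it\mathbb H_\nu/\nu},\qquad \mathsf W_\nu(h)=e^{i\sqrt\nu\,(a(h)+a^*(h))}.$$

**Theorem. (Gibbs Flow as Effective Dynamics)** *For almost every $\xi$, as $\nu\to0$, the state $\Gamma_\nu$ is asymptotic in trace norm to a $\mu$-mixture of coherent states. Moreover, for all real $t_j$ and all finite linear combinations $h_j$ of eigenfunctions of $H$,*

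$$\operatorname{Tr}\Big(\Gamma_\nu\,\alpha_{t_1}(\mathsf W_\nu(h_1))\cdots\alpha_{t_k}(\mathsf W_\nu(h_k))\Big)\longrightarrow\int\exp\Big(2i\sum_{j=1}^k\operatorname{Re}\langle h_j,\phi_{t_j}u\rangle\Big)\,d\mu(u).$$

**Remark 1.1.** The first theorem is not special to white noise. Its proof applies to every operator with form

$$\int\mathsf a\nabla(v/\psi)\cdot\nabla(\bar v/\psi)+m|v|^2,$$

where the matrix $\mathsf a$ and the function $\psi$ are Hölder continuous and uniformly positive. One then takes $\sigma=0$ in Section 2.2, which is Wick ordering. This includes every Hölder Riemannian metric on $\mathbb T^3$. On the other hand, we do not treat interactions more singular than Coulomb, and we give no rate in the quantum limit.

## 1.2 Paracontrolled tangent vectors

We show that the linearization of the Galerkin flow with frequency cutoff $\Lambda$ grows at a rate $C\log\Lambda$. The truncation error is a negative power of $\Lambda$, so the two balance on a fixed time interval, as in Yudovich's theorem [Yud63].

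To obtain this rate, we write a tangent vector at $u$ as

$$w=iBu+w^\sharp.$$

The remainder $w^\sharp$ is one derivative smoother than $u$. The self-adjoint operator $B$ is an average of products of paraproducts, each conjugated by the linear flow. The ansatz is inspired by paracontrolled calculus [GIP15] and by random averaging operators [DNY24], [DNY21]. The cancellation that comes from self-adjointness of $B$ corresponds to the use of unitarity in [Bou97].

We do not use independence between $B$ and $u$. Instead we estimate all possible $B$ at once, by metric entropy and Gaussian isoperimetry. Of the linear flow we use only that it is unitary and commutes with $H$.

The quantum argument combines the path representation of the Bose gas [Gin71], the Duhamel inner product [DLS78], and a convergence lemma of Trotter–Kurtz type [Kur69].

## 1.3 Notations

The torus has volume one, and inner products are antilinear in the first entry. The letters $K,M,N,\Lambda$ denote dyadic numbers $\ge1$, and $\Delta_K$ are the Littlewood–Paley blocks. We write $\mathcal C^r=B^r_{\infty,\infty}$, $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|_{1,4}$ for the norm of $W^{1,4}$, and $\|\cdot\|_{\rm HS}$, $\|\cdot\|_{\rm Tr}$ for the Hilbert–Schmidt and trace norms.

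We put $G=H^{-1}$, $P_{\le N}=\mathbf 1(H\le N^2)$, $P_1=P_{\le1}$, and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. For wave functions, $v_N=P_Nv$. The space $\mathcal H^r$ has norm $\|H^{r/2}v\|_2$. We fix $s\in(\frac12,\frac34]$. Further,

$$\Pi=P_{\le\Lambda},\qquad E_\Lambda=\operatorname{Ran}\Pi,\qquad E_\infty=\bigcup_\Lambda E_\Lambda,\qquad \ell=\log\Lambda .$$

For a real function $F$ we define $\bar\partial F$ by $dF(u)[v]=2\operatorname{Re}\langle\bar\partial F(u),v\rangle$. Outside Appendix B the noise is fixed. Implicit constants may depend on it and on $m,s,V$, but never on $\Lambda$ or $\nu$. Standard tools are listed in Appendix A.

# 2 Anderson Hamiltonian and Gibbs Measure on the 3D Torus

## 2.1 Ground state representation

The operator $H_\xi$ is the limit of $-\Delta+\xi_\delta+c_\delta$, with a compactly supported mollifier and deterministic constants $c_\delta$. We use the following description of its form, from [MO25] and [MvZ22].

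There is a deterministic $\alpha\in(0,\frac12)$ such that, almost surely, there are real $X\in\mathcal C^\alpha$ and $\mathsf Z\in\mathcal C^{\alpha-1}$ for which the form domain is $e^XW^{1,2}$ and

$$\langle e^Xv,H_\xi e^Xv\rangle=\int e^{2X}|\nabla v|^2+\langle\mathsf Z,|v|^2\rangle. \tag{2.1}$$

The mollified operators have the same representation, with $(X_\delta,\mathsf Z_\delta)\to(X,\mathsf Z)$ in probability.

**Lemma 2.1.** *There is a strictly positive $\psi\in\mathcal C^\alpha$ such that $\mathcal H^1=\psi W^{1,2}$ and $H=D^*D$, where*

$$Dv=\big(\psi\nabla(v/\psi),\sqrt m\,v\big),\qquad D(fv)=fDv+(v\nabla f,0). \tag{2.2}$$

*Moreover,*

$$0\le G(x,y)\lesssim|x-y|^{-1},\qquad \|P_{\le N}\|_{L^2\to L^\infty}+N^{-1}\|DP_{\le N}\|_{L^2\to L^\infty}\lesssim N^{3/2}. \tag{2.3}$$

**Proof.** Let $\psi=e^X\varphi$ be a ground state. By (2.1) we may take $\varphi\ge0$. Write $\mathsf Z=\operatorname{div}\mathsf b+c$ with $\mathsf b\in\mathcal C^\alpha$ and $c$ constant. Then $\varphi$ solves a divergence form equation with Hölder coefficients. By the Harnack inequality and Schauder theory [GT01, Chapter 8], $\varphi$ is strictly positive and $C^1$. Testing its equation with $\varphi|v/\psi|^2$ gives $H=D^*D$.

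Thus $H-m$ is conjugate to the diffusion operator $-\psi^{-2}\operatorname{div}(\psi^2\nabla\cdot)$. Its heat kernel is positive, and for $t\le1$

$$e^{-tH}(x,y)+t|\partial_te^{-tH}(x,y)|+t^{1/2}|D_xe^{-tH}(x,y)|\lesssim t^{-3/2}e^{-c|x-y|^2/t}. \tag{2.4}$$

The first two bounds are those of [SC92]. The third follows from them by the elliptic Schauder estimate on balls of radius $c\sqrt t$. Integrating in $t$ gives the bound on $G$. Taking $t=N^{-2}$ gives the other bounds. □

By interpolation, $\mathcal H^r=\psi W^{r,2}$ for $0\le r\le1$. Hence functions in $\mathcal C^{4/5}$ are multipliers of $\mathcal H^{\pm s}$. We will also use these consequences of (2.3):

$$\|fP_{\le N}\|_{\rm HS}\lesssim N^{3/2}\|f\|_2,\qquad \|GP_{>N}\|_{\rm HS}\lesssim N^{-1/2},\qquad (GP_{\le N})(x,x)\lesssim N. \tag{2.5}$$

In particular $P_{\le N}$ has rank $O(N^3)$, and $\mu_0$ is carried by $\mathcal H^{-s}$.

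## 2.2 Renormalization

Put

$$S_\nu=\Big(\frac{\nu H}{e^{\nu H}-1}\Big)^{1/2},\qquad G_\nu=S_\nu^2G,\qquad \sigma_\nu(x)=G_\nu(x,x)-\varrho_\nu .$$

By (2.3), $G_\nu(x,x)\lesssim\nu^{-1/2}$. The next statement says that the divergent part of this density is constant in space. It is proved in Appendix B.

**Proposition 2.2.** *There is $\kappa>0$ such that, almost surely, $\sigma_\nu$ converges in $\mathcal C^{\kappa-1}$ to a limit $\sigma$ as $\nu\to0$.*

Let $S$ be a function of $H$ with $0\le S\le1$ and $\Lambda_S:=2+\sup_x(S^2G)(x,x)<\infty$. Given a real $\tilde\sigma\in\mathcal C^{\kappa-1}$, and with $\mathbb E$ the expectation under $\mu_0$, define

$$\rho[S]=|Su|^2-\mathbb E|Su|^2+\tilde\sigma,\qquad \Phi[S]=V*\rho[S],$$

$$U[S]=\tfrac12\langle\rho[S],\Phi[S]\rangle-\tfrac12\mathbb E\langle\rho[S],\Phi[S]\rangle,\qquad \mathcal N[S]=\bar\partial U[S]=S(\Phi[S]\,Su).$$

**Lemma 2.3.** *There is $\kappa'>0$ such that, for all $p<\infty$, the differences*

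$$\|\Phi[S]-\Phi[S\Pi]\|_{\mathcal C^{4/5}},\qquad\|\mathcal N[S]-\mathcal N[S\Pi]\|_{\mathcal H^{-s}},\qquad U[S]-U[S\Pi]$$

*are $O(\Lambda^{-\kappa'})$ in $L^p(\mu_0)$. Moreover,*

$$\mathbb E\langle\rho[S],\Phi[S]\rangle\lesssim\log\Lambda_S,\qquad \mathbb E\|\Phi[S]\|_{\mathcal C^{9/10}}^p+\mathbb Ee^{-pU[S]}\lesssim_p1 .$$

*The bounds are uniform in $S$, and uniform for bounded $\|\tilde\sigma\|_{\mathcal C^{\kappa-1}}$, $v_0$ and $\|\vartheta\|_\infty$.*

**Proof.** By (2.3) and the Hardy–Littlewood–Sobolev inequality, the standard deviation of $\int f\rho[S]$ is

$$\|G^{1/2}SfSG^{1/2}\|_{\rm HS}\lesssim\min\big(\|f\|_{3/2},\Lambda_S\|f\|_1\big). \tag{2.6}$$

So $\Delta_K\rho[S](x)$ has standard deviation $O(\min(K,\Lambda_S))$. Together with $\hat V(k)\lesssim\langle k\rangle^{-2}$, this gives the logarithmic bound. By (A.1), $\Delta_K\Phi[S](x)$ has standard deviation

$$O\big(K^{-2}\min(K,\Lambda_S)\big). \tag{2.7}$$

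Replacing $S$ by $S\Pi$ changes the operator in (2.6) by $O(\Lambda^{-1/4}\|f\|_\infty)$ in Hilbert–Schmidt norm, by (2.5) and Hölder's inequality. Hence $\Delta_K\Phi[S](x)$ changes by $O(\min(K^{-1},K\Lambda^{-1/4}))$ in $L^2(\mu_0)$. Hypercontractivity and Besov embedding give the claims on $\Phi$. The claim on $\mathcal N$ follows by multiplication, and the claim on the difference of the $U$'s by the Poincaré inequality.

The exponential bound is Nelson's argument [Nel66]. Since $\hat V\ge0$, we have $U[S\Pi]\ge-C\log\Lambda$ for $\Lambda\ge2$. Thus $\mu_0(U[S]<-C\log\Lambda-1)\lesssim_q\Lambda^{-\kappa'q}$ for all such $\Lambda$ and all $q$. □

We use the subscript $\Lambda$ for $(S,\tilde\sigma)=(\Pi,\sigma)$, and the subscript $\nu$ for $(S,\tilde\sigma)=(S_\nu,\sigma_\nu)$. By the lemma and Proposition 2.2, both families converge in every $L^p(\mu_0)$ to the same limits $\Phi,\mathcal N,U$. The same holds for $\int f\rho$ with $f$ smooth. Since $\rho_\nu=|S_\nu u|^2-\varrho_\nu$, the limit $\mathcal N(u)=\Phi(u)u$ is the nonlinearity of (1.1).

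Define the probability measures

$$d\mu\propto e^{-U}d\mu_0,\qquad d\mu_\Lambda\propto e^{-U_\Lambda}d\mu_0 .$$

The densities of $\mu_\Lambda$ converge to that of $\mu$ in every $L^p(\mu_0)$, $p<\infty$. The *Galerkin approximation*

$$i\partial_tu=Hu+\mathcal N_\Lambda(u) \tag{2.8}$$

is a Hamiltonian ODE on $E_\Lambda$ and is linear on the complement. Its flow $\phi^\Lambda_t$ is global and preserves $\|\Pi u\|_2$ and $\mu_\Lambda$.

# 3 Estimates for Words of Paraproducts

In this section $\Lambda$ is large. Operators act on $E_\Lambda$ and are extended by zero when needed. We use the weight

$$\omega_N=N^{1/2}+\ell^{1/2}N^{1/4},\qquad \sum_{N\le\Lambda}\omega_N^2/N\lesssim\ell,\qquad\omega_\Lambda\lesssim\Lambda^{1/2}.$$

For $v\in E_\Lambda$ and an operator $B$, set

$$[v]_q=\max_N\omega_N^{-1}\big(\|v_N\|_q+N^{-1}\|Dv_N\|_q+N\|DGv_N\|_q\big),\qquad \|v\|_Y=\sum_N\omega_N\|v_N\|_2,$$

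$$\|B\|_*=\max\big(\|B\|_{\mathcal H^1\to\mathcal H^1},\|B\|_{\mathcal H^{-1}\to\mathcal H^{-1}}\big).$$

Note that $[v]_2\asymp\max_N\omega_N^{-1}\|v_N\|_2$ and

$$\|P_NBP_{N'}\|\lesssim\min(N/N',N'/N)\|B\|_*. \tag{3.1}$$

So $B$ has norm $O(\|B\|_*)$ for each of $\|\cdot\|_2$, $[\cdot]_2$ and $\|\cdot\|_Y$.

## 3.1 Deterministic bounds

For real $f$, define the self-adjoint paraproduct and its remainder by

$$T_f=\sum_K\Pi P_{>K}(\Delta_Kf)P_{>K}\Pi,\qquad T'_f=\Pi f\Pi-T_f .$$

**Lemma 3.1. (Products and Paraproducts)** *For $a,v\in E_\Lambda$ and $(p,q)\in\{(4,4),(\infty,2)\}$,*

$$\|V*(\bar av)\|_{1,4}\lesssim[a]_{12}\|v\|_Y, \tag{3.2}$$

$$\|\Pi f\Pi\|_*\lesssim\|f\|_{1,4},\qquad\|T_f\|_*\lesssim\|f\|_{B^0_{\infty,1}}\lesssim\|f\|_{1,4}, \tag{3.3}$$

$$\|T'_fv\|_Y\lesssim\ell\,\|f\|_{B^1_{p,\infty}}[v]_q. \tag{3.4}$$

**Proof.** For (3.2) it suffices, by (A.1), to test $\bar av$ against $f$ in the unit ball of $W^{1,4/3}\subset L^{12/5}$. If $N\le N'$, Hölder's inequality gives

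$$|\langle a_N,fv_{N'}\rangle|\lesssim\omega_N[a]_{12}\|v_{N'}\|_2.$$

If $N>N'$, write $\langle a_N,fv_{N'}\rangle=\langle DGa_N,D(fv_{N'})\rangle$. By (2.2) and Sobolev embedding, this is at most

$$\frac{\omega_N}N[a]_{12}\big(\|f\|_{12/5}\|Dv_{N'}\|_2+\|\nabla f\|_{4/3}\|v_{N'}\|_6\big)\lesssim\frac{N'}N\omega_N[a]_{12}\|v_{N'}\|_2 .$$

Summing over $N$ and $N'$ proves (3.2).

The bounds (3.3) on $\mathcal H^1$ follow from (2.2), Bernstein's inequality and $\|P_{>K}v\|_2\le K^{-1}\|v\|_{\mathcal H^1}$. The bounds on $\mathcal H^{-1}$ follow by duality.

For (3.4), normalize both norms on the right and write $f_K=\Delta_Kf$. Then $T'_fv=\sum_Kr_K$, where

$$r_K=\Pi\big(f_Kv_{\le K}+P_{\le K}f_Kv_{>K}\big).$$

Let $K\le\Lambda$. We have $\|f_Kv_{\le K}\|_2\lesssim\omega_K/K$ and $\|D(f_Kv_{\le K})\|_2\lesssim\omega_K$. For $z\in\operatorname{Ran}P_{\le K}$ and $N>K$,

$$|\langle f_Kz,v_N\rangle|=|\langle D(f_Kz),DGv_N\rangle|\lesssim\|z\|_2\,\omega_N/N .$$

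Hence $\|P_Nr_K\|_2\lesssim\omega_K\min(K^{-1},N^{-1})$ for all $N$, and $\|r_K\|_Y\lesssim\omega_K^2/K$. For $K>\Lambda$ only the first term of $r_K$ is present, and $\|r_K\|_Y\lesssim\omega_\Lambda^2/K$. The sum over $K$ is $O(\ell)$. □

A *letter* is an operator $e^{itH}T_fe^{-itH}$ with $|t|\le1$ and $\|f\|_{1,4}\le c_0$. By (3.3) we can fix $c_0>0$ so that every letter has $\|\cdot\|_*\le\frac12$. Let $\mathcal B$ be the set of *words*, that is, of finite products of letters, including the identity. It is closed under products and adjoints.

**Lemma 3.2. (Words)**

a) *For $M\le\Lambda$, the set $\mathcal B$ has an $M^{-1}$-net $\mathcal B_M\subset\mathcal B$ for $\|\cdot\|_*$, with $\mathcal B_1=\{0\}$ and $\log|\mathcal B_M|\lesssim M^2\omega_M^2$.*

b) *For $B\in\mathcal B$, we have $\|[B,G]\|_{\rm Tr}\lesssim\ell$ and $|\operatorname{Tr}(f[B,G])|\lesssim\ell\|f\|_2$.*

**Proof.** a) Letters are $\Lambda^2$-Lipschitz in $t$. By (3.3) and (A.2), for $\varepsilon\in[\Lambda^{-1},1]$ they have an $\varepsilon$-net of log-cardinality $O(\varepsilon^{-3}+\ell)$.

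A word of length $n\ge\log_2M$ is within $M^{-1}$ of $0$. For smaller $n\ge1$, it suffices to approximate each letter within $\varepsilon=2^{n-1}/(nM)$. This costs $O(n^42^{-3n}M^3+n\ell)$. Taking the union over $n$ gives

$$\log|\mathcal B_M|\lesssim M^3+\ell\log(2M)\lesssim M^2\omega_M^2.$$

b) Consider first $T_\varphi$ with $\|\varphi\|_{1,4}\le c_0$, and let $N\ge N'$. Put $\tilde\varphi=\sum_{K<N'}\Delta_K\varphi$, so that $\|\nabla\tilde\varphi\|_2\lesssim1$. Then

$$P_N[T_\varphi,G]P_{N'}=P_NG[H,\tilde\varphi]GP_{N'}.$$

By (2.2),

$$\langle v,[H,\tilde\varphi]v'\rangle=\langle Dv,(v'\nabla\tilde\varphi,0)\rangle-\langle(v\nabla\tilde\varphi,0),Dv'\rangle.$$

Using (2.3) at the lower frequency, we obtain

$$\|P_N[T_\varphi,G]P_{N'}\|_{\rm HS}\lesssim(NN')^{-2}\,N N'^{3/2}=N^{-1}N'^{-1/2}. \tag{3.5}$$

The same bound holds for every letter $T$, and for the adjoint block. Each block has rank $O(N'^3)$, hence trace norm $O(N'/N)$. These sum to $O(\ell)$.

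Now let $\|A\|_*,\|A'\|_*\le1$. By (2.5), $\|P_{M'}fP_M\|_{\rm HS}\lesssim(MM')^{3/4}\|f\|_2$. So (3.1) gives

$$\|P_{N'}A'fAP_N\|_{\rm HS}\lesssim(NN')^{3/4}\|f\|_2 .$$

With (3.5), this yields

$$|\operatorname{Tr}(fA[T,G]A')|\lesssim\|f\|_2\sum_{N'\le N\le\Lambda}(N'/N)^{1/4}\lesssim\ell\|f\|_2 .$$

For a word of length $n$, the Leibniz rule produces $n$ such terms, each with a factor $2^{1-n}$. This proves both bounds. □

The last ingredient is the *exchange operator* $\Sigma$ on $L^2$, with kernel $V(x-y)(GP_{>\Lambda})(x,y)$.

**Lemma 3.3.** *The operator $\Sigma$ is self-adjoint, and $\|\Sigma\|\lesssim\Lambda^{-1}$.*

**Proof.** With $e_k=e^{2\pi ik\cdot x}$, we have $\Sigma=\sum_k\hat V(k)e_kGP_{>\Lambda}e_{-k}$, a sum of nonnegative operators. The terms with $|k|\le\Lambda$ contribute $O(\Lambda\cdot\Lambda^{-2})$. The others are dominated by

$$C\sum_k(\Lambda^2+|2\pi k|^2)^{-1}e_kGe_{-k}.$$

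By (2.3), this operator has kernel $O(e^{-c\Lambda|x-y|}|x-y|^{-2})$. Schur's test concludes. □

## 3.2 Probabilistic bounds

For $u\in E_\Lambda$, let $Z_B(u)=V*\big(\bar u\,Bu-(BG)(x,x)\big)$. The subtracted term is the Gaussian mean of $\bar u\,Bu$, and $\Phi_\Lambda=Z_{\rm Id}+V*\sigma$. Define

$$\mathcal Q(u)=[u]_{12}+\ell^{-1}\|\Phi_\Lambda(u)\|_{\mathcal C^1}+\ell^{-1}\sup_{B\in\mathcal B}\|Z_B(u)\|_{1,4}+\Lambda^{1/4}\sup_{B\in\mathcal B}|\langle u,[\Sigma,B]u\rangle| .$$

**Proposition 3.4.** *For every $A>0$ there is $R$ such that $\mu_0(\mathcal Q(\Pi u)>R)\le\Lambda^{-A}$ for all large $\Lambda$.*

**Proof.** We write $u$ for $\Pi u$.

*Step 1: linear terms.* Fix $B$ with $\|B\|_*\le1$. Then $Bu$ is Gaussian with covariance at most $G$. By (2.3), the bracket with index $N$ in the definition of $[Bu]_{12}$ has mean $O(N^{1/2})$. It is $O(N^{1/4})$-Lipschitz in $u\in\mathcal H^1$, by interpolating (2.3) with the $L^2$ bounds. Gaussian concentration gives

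$$\mu_0([Bu]_{12}>R)\le\Lambda^{-cR^2}\qquad\text{for }R\ge R_0. \tag{3.6}$$

*Step 2: a single quadratic term.* Since $\|G^{-1/2}BG^{1/2}\|\le1$, the standard deviation of $\Delta_KZ_B(x)$ also satisfies (2.7), with $\Lambda_S\lesssim\Lambda$. Hypercontractivity gives

$$\mathbb E\|Z_B\|_{1,4}\lesssim\sum_K\min(1,\Lambda/K)\lesssim\ell .$$

Together with Bernstein's inequality it also gives, for $p\ge4$,

$$\mathbb E\|Z_{\rm Id}\|^p_{\mathcal C^1}\le(Cp)^p\sum_KK^3\min(1,\Lambda/K)^p\le(C'p)^p\Lambda^3.$$

Taking $p=\ell$ controls the second term of $\mathcal Q$.

*Step 3: all words.* For $\|B\|_*\le1$ and $R_0$ large, the set

$$\Omega_B=\{u':[u']_{12}+[Bu']_{12}\le R_0,\ \|Z_B(u')\|_{1,4}\le R_0\ell\}$$

has measure at least $\frac12$. By (A.3), outside an event of probability $\exp(-R_1^2M^2\omega_M^2)$ we can write

$$u=u'+\eta,\qquad u'\in\Omega_B,\qquad\|\eta\|_{\mathcal H^1}\le R_1M\omega_M .$$

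Suppose also that $[u]_{12}\le R_1$. Since $\eta=u-u'$, we then have $\|\eta_N\|_2\lesssim\min(\omega_N,M\omega_M/N)$, with constants depending on $R_1$. Hence $\|\eta\|_Y\lesssim\omega_M^2$. Now

$$Z_B(u)=Z_B(u')+V*(\bar\eta\,Bu'+\bar u\,B\eta),$$

so (3.2) and $\ell\le\omega_M^2$ give

$$\|Z_B(u)\|_{1,4}\lesssim\omega_M^2. \tag{3.7}$$

Apply this, for $2\le M\le\Lambda$, to all operators $\frac M3(B'-B'')$ with $B'\in\mathcal B_M$, $B''\in\mathcal B_{M/2}$ and $\|B'-B''\|_*\le3/M$. By Lemma 3.2a and (3.6), the total exceptional probability is at most $\Lambda^{-A-1}$ if $R_1$ is large.

Given $B\in\mathcal B$, let $B_M$ be a closest point in $\mathcal B_M$, and write

$$B=\sum_{2\le M\le\Lambda}(B_M-B_{M/2})+(B-B_\Lambda).$$

By (3.7), the sum contributes $O(\sum_M\omega_M^2/M)=O(\ell)$ to $\|Z_B(u)\|_{1,4}$. By (3.2), applied also under the expectation, the last term contributes $O(\omega_\Lambda^2/\Lambda)=O(1)$.

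*Step 4: the exchange term.* Take $M\asymp\Lambda^{1/4}$. When $[u]_{12}\le R_1$ we have $\|u\|_2^2\lesssim\Lambda$. So, by Lemma 3.3, replacing $B$ by $B_M$ changes $\langle u,[\Sigma,B]u\rangle$ by $O(M^{-1})$.

For fixed $B$, this variable has mean $\operatorname{Tr}(\Sigma[B,G])=O(\ell/\Lambda)$, by Lemma 3.2b. Its standard deviation is $O(\|G\|_{\rm HS}\|\Sigma\|)=O(\Lambda^{-1})$. Exponential tails and a union bound over $\mathcal B_M$ give the bound $C_A\Lambda^{-1}M^2\omega_M^2\lesssim_A\Lambda^{-1/4}$, outside probability $\Lambda^{-A-1}$. □

# 4 Global Gibbs Dynamics of the Anderson Hartree NLS

## 4.1 The linearized flow

Let $u(t)\in E_\Lambda$ solve (2.8), and abbreviate $\Phi_t=\Phi_\Lambda(u(t))$. The linearized equation is

$$i\partial_tw=Hw+\Pi(\Phi_tw+gu),\qquad g=2V*\operatorname{Re}(\bar uw). \tag{4.1}$$

**Proposition 4.1. (Logarithmic Growth Rate)** *Suppose that $\mathcal Q(u(t))\le R$ on an interval of length at most $1$ containing $t_*$. Then, on this interval,*

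$$\Lambda^{-1/2}\|w\|_2+\|g\|_\infty+\Lambda^{1/4}|\operatorname{Re}\langle u,\Sigma w\rangle|\le C_R\,\Lambda^{C_R|t-t_*|}\|w(t_*)\|_Y .$$

**Proof.** We take $t\ge t_*$, the other case being the same. Constants may depend on $R$. We have $\|\Phi_t\|_{1,4}+\|\Phi_t\|_{\mathcal C^1}\lesssim\ell$.

Define a self-adjoint operator $B(t)$ by

$$\partial_tB=-i[H+T_{\Phi_t},B]-T_g,\qquad B(t_*)=0,$$

and put $w^\sharp=w-iBu$. Using $i\partial_tu=(H+T_{\Phi_t}+T'_{\Phi_t})u$, we find

$$(i\partial_t-H)w^\sharp=\Pi\Phi_tw^\sharp+iT'_{\Phi_t}Bu-iBT'_{\Phi_t}u+T'_gu. \tag{4.2}$$

Let $\mathcal U$ be the propagator of $H+T_{\Phi_t}$. Then

$$B(t)=-\int_{t_*}^t\mathcal U(t,\tau)\,T_{g(\tau)}\,\mathcal U(t,\tau)^*\,d\tau.$$

Expand $\mathcal U(t,\tau)e^{i(t-\tau)H}$ in its Dyson series. The term of order $n$ is an integral of words, with total weight at most $(C\ell(t-\tau))^n/n!$. Hence $B(t)$ lies in $b(t)$ times the closed absolutely convex hull of $\mathcal B$, where

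$$b(t)=C\int_{t_*}^te^{C\ell(t-\tau)}\|g(\tau)\|_{1,4}\,d\tau. \tag{4.3}$$

Since $B$ is self-adjoint, the Gaussian mean of $2\operatorname{Re}(\bar u\,iBu)$ is the diagonal of a commutator. More precisely,

$$g=2\operatorname{Re}\big(iZ_B(u)\big)+iV*\big([B,G](x,x)\big)+2V*\operatorname{Re}(\bar uw^\sharp).$$

Put $y=\ell b+\|w^\sharp\|_Y$. The definition of $\mathcal Q$, Lemma 3.2b and (3.2) bound the three terms in turn, and give

$$\|g\|_{1,4}\lesssim y. \tag{4.4}$$

By (4.3), $\partial_tb\lesssim y$. By (3.3) and (3.4), the four terms on the right of (4.2) have $Y$-norms bounded by constants times

$$\ell\|w^\sharp\|_Y,\qquad\ell^2b,\qquad\ell^2b,\qquad\ell\|g\|_{1,4}.$$

Since $e^{itH}$ is an isometry of $Y$, we obtain

$$y(t)\le\|w(t_*)\|_Y+C\ell\int_{t_*}^ty .$$

Gronwall's lemma gives $y(t)\le\Lambda^{C(t-t_*)}\|w(t_*)\|_Y$.

It remains to bound the left side of the claim by $y$. We have $\|w\|_2\lesssim\Lambda^{1/2}y$, and $\|g\|_\infty\lesssim y$ by (4.4). Finally,

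$$2\operatorname{Re}\langle u,\Sigma w\rangle=i\langle u,[\Sigma,B]u\rangle+2\operatorname{Re}\langle u,\Sigma w^\sharp\rangle=O(\Lambda^{-1/4}y),$$

by the definition of $\mathcal Q$ and Lemma 3.3. □

## 4.2 The Liouville operator

For $h\in E_\infty$ let $F_h(u)=e^{2i\operatorname{Re}\langle h,u\rangle}$, and let $\mathcal D$ be the span of these functions. It is dense in $L^2(\mu)$. On $\mathcal D$ define

$$\mathcal LF(u)=dF(u)\big[-i(Hu+\mathcal N(u))\big].$$

Define $\mathcal L_\Lambda$ in the same way, with $\mathcal N_\Lambda$ in place of $\mathcal N$.

We need two identities. Let $\mathsf K_h$ be the Hilbert–Schmidt operator with kernel $h(x)V(x-y)\bar h(y)$. For any operator $\mathsf K$, the $L^2(\mu_0)$ norm of $\langle u,\mathsf Ku\rangle$ is $O(\|\mathsf K\|_{\rm HS})$. Hence $\gamma=\int|u\rangle\langle u|\,d\mu$ is a Hilbert–Schmidt operator.

With $\mathcal E_\Lambda=\langle\Pi u,H\Pi u\rangle+U_\Lambda$, we have $\mathcal L_\Lambda F_h=i\,d\mathcal E_\Lambda[ih]\,F_h$. Integrating by parts against $\mu_\Lambda$ in the direction $ih$, and letting $\Lambda\to\infty$, gives

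$$\int\bar F_k\,\mathcal LF_h\,d\mu=-2\operatorname{Im}\langle k,h\rangle\int F_{h-k}\,d\mu, \tag{4.5}$$

$$\|\mathcal LF_h\|_{L^2(\mu)}^2=2\langle h,Hh\rangle+2\int\langle|h|^2,\Phi\rangle\,d\mu+2\operatorname{Tr}(\mathsf K_h\gamma). \tag{4.6}$$

By (4.5), $\mathcal L$ is skew-symmetric. We use the same letter for its closure. By Fourier inversion and mollification, the domain of the closure contains the compactly supported Lipschitz functions of $\Pi u$, and $\mathcal L$ acts on them by the same formula.

**Theorem 4.2.** *For almost every $\xi$, the operator $\mathcal L$ is essentially skew-adjoint on $\mathcal D$.*

**Proof.** We will find $t_0>0$ with the following property. For every $F\in\mathcal D$ there are paths $\Theta_\Lambda(t)$ in the domain of $\mathcal L$, of class $C^1$ in $L^2(\mu)$, such that, uniformly for $|t|\le t_0$,

$$\Theta_\Lambda(0)\to F,\qquad\|\Theta_\Lambda(t)\|\le\|F\|+o(1),\qquad\|(\partial_t-\mathcal L)\Theta_\Lambda(t)\|\to0. \tag{4.7}$$

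Here the norms are those of $L^2(\mu)$.

This suffices. If $\mathcal L^*\zeta=\pm\zeta$, then (4.7) gives $\langle\zeta,\Theta_\Lambda(\pm t_0)\rangle\to e^{t_0}\langle\zeta,F\rangle$. Thus $e^{t_0}|\langle\zeta,F\rangle|\le\|\zeta\|\|F\|$ for all $F\in\mathcal D$, and $\zeta=0$.

*Step 1: a cutoff.* Let $A$ be a large absolute constant, and let $R$ be given by Proposition 3.4. Choose $t_0\le1$ with $C_{R+3}t_0\le\frac18$. Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,2]$ and $0$ on $[3,\infty)$. Put

$$\mathcal Q^*(u)=\sup_{|t|\le t_0}\mathcal Q(\Pi\phi^\Lambda_tu),\qquad\theta=\chi(\mathcal Q^*-R),\qquad\Theta_\Lambda(t)=\theta\cdot F\circ\phi^\Lambda_t .$$

In this step $c$ denotes absolute exponents, independent of $A$, and $\Lambda$ is large.

If $\mathcal Q(\Pi u)\le R+3$, then $\|\Pi u\|_2\le\Lambda$. On the ball of radius $2\Lambda$ in $E_\Lambda$, which is invariant, $\mathcal Q$ is $\Lambda^c$-Lipschitz and the vector field is bounded by $\Lambda^c$. Take a time grid with $\Lambda^c$ points. The invariance of $\mu_\Lambda$, Proposition 3.4 and the Cauchy–Schwarz inequality give

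$$\mu_\Lambda(\mathcal Q^*>R+1)\lesssim\Lambda^{c-A/2}.$$

The same bound holds for $\mu$. Indeed, $\mu\lesssim\mu_\Lambda$ on $\{|U-U_\Lambda|\le1\}$, and by Lemma 2.3 the complement has measure smaller than every power of $\Lambda$.

Since $F$ is bounded and $\mu_\Lambda\to\mu$ in total variation, the first two claims in (4.7) follow. On the support of $\theta$, Proposition 4.1 bounds the differential of $\phi_t^\Lambda$ by $\Lambda^c$. So $|d\theta|\le\Lambda^c\mathbf 1(\mathcal Q^*>R+1)$ almost everywhere, and $\|\mathcal L\theta\|\to0$ if $A$ is large enough.

*Step 2: the truncation error.* It remains to show that $\theta(\mathcal L-\mathcal L_\Lambda)(F\circ\phi_t^\Lambda)\to0$ in $L^4(\mu_0)$, and hence in $L^2(\mu)$. We may assume that $F$ is real. Put

$$v=\Pi u,\qquad z=u-v,\qquad w=-i\bar\partial(F\circ\phi^\Lambda_t)(v).$$

The flow is symplectic. Therefore $w$ is the value at time $0$ of the solution of (4.1) whose value at time $t$ is $-i\bar\partial F(\phi_t^\Lambda v)$. The latter has $Y$-norm $O_F(\ell^{1/2})$. With $y_*=\ell^{1/2}\Lambda^{1/8}$, Proposition 4.1 gives, on the support of $\theta$,

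$$\|w\|_2\lesssim\Lambda^{1/2}y_*,\qquad\|g\|_\infty\lesssim y_*,\qquad|\operatorname{Re}\langle v,\Sigma w\rangle|\lesssim\Lambda^{-1/4}y_* .$$

There we also have $\|v\|_{12}\lesssim\Lambda^{1/2}$ and $\|\Phi_\Lambda\|_\infty\lesssim\ell$.

Let $\Psi=V*{:}|z|^2{:}$, so that $\Phi=\Phi_\Lambda+2V*\operatorname{Re}(\bar vz)+\Psi$. Then

$$\begin{aligned}(\mathcal L_\Lambda-\mathcal L)(F\circ\phi^\Lambda_t)&=2\operatorname{Re}\langle\mathcal N-\mathcal N_\Lambda,w\rangle\\&=2\operatorname{Re}\langle z,\Phi_\Lambda w+gv\rangle+\int g\,{:}|z|^2{:}\\&\quad+4\int\operatorname{Re}(\bar vz)\,V*\operatorname{Re}(\bar zw)+2\operatorname{Re}\langle\Psi z,w\rangle\\&=:\mathrm{(I)}+\mathrm{(II)}+\mathrm{(III)}+\mathrm{(IV)}.\end{aligned}$$

The functions $\theta,w,g$ depend only on $v$. Under $\mu_0$, the field $z$ is independent of $v$ and has covariance $GP_{>\Lambda}\le\Lambda^{-2}$. We estimate the $L^2$ norms conditionally on $v$.

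- (I) is $O(\Lambda^{-1}\|\Phi_\Lambda w+gv\|_2)=O(\ell\Lambda^{-1/2}y_*)$.
- (II) is $O(\|GP_{>\Lambda}\|_{\rm HS}\|g\|_\infty)=O(\Lambda^{-1/2}y_*)$.
- (III) has mean $2\operatorname{Re}\langle v,\Sigma w\rangle=O(\Lambda^{-1/4}y_*)$. Its standard deviation is at most $C\Lambda^{-2}\|v(x)V(x-y)w(y)\|_{L^2_{x,y}}$. By Hölder's inequality this is $O(\Lambda^{-2}\|v\|_{12}\|V\|_{12/5}\|w\|_2)=O(\Lambda^{-1}y_*)$.
- In (IV), $\Psi z$ is the sum of $\Sigma z$ and a term in the third chaos. The first contributes $O(\Lambda^{-2}\|w\|_2)$. Symmetrization does not increase the norm of a kernel, so the second is bounded by a constant times the expression in which the last factor $z$ is replaced by an independent copy. Since $\mathbb E\Psi(x)^2\lesssim1$ by (2.6), this gives $O(\Lambda^{-1}\|w\|_2)=O(\Lambda^{-1/2}y_*)$.

By hypercontractivity the same bounds hold in $L^4$. The total is $O(\ell^{1/2}\Lambda^{-1/8})$, which proves (4.7). □

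## 4.3 Existence and uniqueness of the flow

The next lemma is a version of the Trotter–Kurtz theorem. We use it for both the Galerkin and the quantum dynamics.

**Lemma 4.3.** *Let $\mathcal A_n$ be skew-adjoint operators on Hilbert spaces $\mathcal K_n$, and let $J_n:\mathcal D\to\operatorname{Dom}\mathcal A_n$ be linear. Suppose that, for all $h\in E_\infty$ and $F'\in\mathcal D$,*

$$\limsup\|J_nF'\|\le\|F'\|,\qquad\limsup\|\mathcal A_nJ_nF_h-J_nF'\|\le\|\mathcal LF_h-F'\|. \tag{4.8}$$

*Then, for all $t\in\mathbb R$ and $F,F'\in\mathcal D$,*

$$\limsup\|e^{t\mathcal A_n}J_nF-J_nF'\|\le\|e^{t\mathcal L}F-F'\|.$$

**Proof.** Let $t>0$, the other case being the same. The path $\tau\mapsto e^{\tau\mathcal L}F$ is continuous in the graph norm, and $\mathcal D$ is a core. So for each $\varepsilon>0$ there is a piecewise affine path $\Theta$ in a finite-dimensional subspace of $\mathcal D$ with

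$$\Theta(0)=F,\qquad\|\Theta(t)-e^{t\mathcal L}F\|+\int_0^t\|\Theta'-\mathcal L\Theta\|\,d\tau\le\varepsilon. \tag{4.9}$$

Approximate each of the finitely many $\mathcal LF_h$ involved by an element of $\mathcal D$. Then (4.8) and the triangle inequality give

$$\limsup\|J_n\Theta'-\mathcal A_nJ_n\Theta\|\le\|\Theta'-\mathcal L\Theta\|.$$

The norms on the left are bounded uniformly in $\tau$ and in large $n$. By Duhamel's formula, $\limsup\|e^{t\mathcal A_n}J_nF-J_n\Theta(t)\|\le\varepsilon$. The claim follows. □

A *mild solution* of (1.1) is a path $u\in C(\mathbb R;\mathcal H^{-s})$ with $\mathcal N(u)\in L^1_{\rm loc}(\mathbb R;\mathcal H^{-s})$ and

$$u(t)=e^{-itH}u(0)-i\int_0^te^{-i(t-\tau)H}\mathcal N(u(\tau))\,d\tau .$$

The map $\mathcal N$ is defined $\mu$-almost everywhere. The statements below do not depend on the choice of its version.

**Theorem 4.4.** *For almost every $\xi$ the following holds.*

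a) *For every $T$, the paths $t\mapsto\phi^\Lambda_tu$ converge in $\mu$-probability in $C([-T,T];\mathcal H^{-s})$. The limit $t\mapsto\phi_tu$ is a global mild solution for $\mu$-almost every $u$.*

b) *Each $\phi_t$ preserves $\mu$, and $e^{t\mathcal L}F=F\circ\phi_t$. In particular $\phi_{t+t'}=\phi_t\circ\phi_{t'}$ almost everywhere.*

c) *Let $u(\cdot)$ be a random mild solution with $\operatorname{Law}u(t)\le C_T\mu$ for $|t|\le T$ and all $T$. Then $u(t)=\phi_t(u(0))$ almost surely.*

**Proof.** Apply Lemma 4.3 with $\mathcal K_\Lambda=L^2(\mu_\Lambda)$, with $J_\Lambda$ the inclusion, and with the unitary groups $F\mapsto F\circ\phi^\Lambda_t$. The hypothesis (4.8) follows from Lemma 2.3. Thus $F\circ\phi_t^\Lambda\to e^{t\mathcal L}F$ in $\mu$-probability for every $F\in\mathcal D$. Take $F=F_{\lambda h}$ with $\lambda\in\mathbb R$. By Lévy's continuity theorem, every coordinate of $\phi_t^\Lambda$ is Cauchy in probability.

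The laws of $\phi^\Lambda_t$ under $\mu$ converge to $\mu$ in total variation, so their high-frequency tails are uniformly small. Hence $\phi_t^\Lambda$ converges in probability in $\mathcal H^{-s}$, and its limit $\phi_t$ preserves $\mu$. This proves b).

By Lusin's theorem and Lemma 2.3, $\mathcal N_\Lambda\circ\phi^\Lambda_t\to\mathcal N\circ\phi_t$ in probability for each $t$. By the invariance of $\mu_\Lambda$, the integrals $\int_{-T}^T\|\mathcal N_\Lambda(\phi_t^\Lambda u)\|^2_{\mathcal H^{-s}}dt$ are bounded in probability. So the convergence holds in probability in $L^1([-T,T];\mathcal H^{-s})$. Duhamel's formula gives a).

For c), take $F\in\mathcal D$ and $\Theta$ as in (4.9), and differentiate $\tau\mapsto\Theta(t-\tau)(u(\tau))$. The bound on the laws gives

$$\mathbb E\big|F(u(t))-F(\phi_tu(0))\big|\le C_T\varepsilon.$$

Since $\varepsilon$ is arbitrary and countably many $F\in\mathcal D$ separate points, c) follows. □

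# 5 Mean-Field Limit of the Bose Gas at Positive Temperature

## 5.1 Precise formulation

Write $\mathbb H_\nu=\mathbb H^0+\mathbb U$, where $\mathbb H^0=\nu\sum_jH_{x_j}$. Let $\mathsf n=\nu\sum_j\delta_{x_j}$. We fix the constant in (1.3) so that $\mathbb U$ is multiplication by

$$\mathbb U=\frac12\iint_{x\ne y}V(x-y)\,(\mathsf n-\varrho_\nu)(dx)\,(\mathsf n-\varrho_\nu)(dy)-\frac12\mathbb E\langle\rho_\nu,V*\rho_\nu\rangle. \tag{5.1}$$

By Lemma 2.1 and Sobolev embedding, $V\in L^2$ is infinitesimally form bounded with respect to $H$. So $\mathbb H_\nu$ is defined on each sector as a form sum. We put

$$\mathcal Z^0=\operatorname{Tr}e^{-\mathbb H^0},\qquad\Gamma^0=e^{-\mathbb H^0}/\mathcal Z^0,\qquad\langle A\rangle=\operatorname{Tr}(\Gamma_\nu A).$$

For $u\in\mathcal H^{-s}$, let $\Xi_u$ be the normalized coherent state with one-particle wave function $\nu^{-1/2}S_\nu u$.

**Definition 5.1.** *A uniformly bounded family of operators $A_\nu$ has symbol $F\in L^\infty(\mu)$ if*

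$$\int\|(A_\nu-F(u))\Xi_u\|^2\,d\mu(u)\to0 .$$

Sums and products of such families have the sums and products of their symbols as symbols. The Weyl operators $\mathsf W_\nu(h)$ have symbol $F_h$, because

$$\langle\Xi_u,\mathsf W_\nu(h)\Xi_u\rangle=e^{-\nu\|h\|_2^2/2}F_h(S_\nu u).$$

**Theorem 5.2.** *For almost every $\xi$, as $\nu\to0$, the following holds.*

a) *$\operatorname{Tr}e^{-\mathbb H_\nu}/\mathcal Z^0\to\int e^{-U}d\mu_0$, and*

$$\Big\|\Gamma_\nu-\int|\Xi_u\rangle\langle\Xi_u|\,d\mu(u)\Big\|_{\rm Tr}\to0 .$$

b) *If $A_\nu$ has symbol $F$, then $\alpha_t(A_\nu)$ has symbol $F\circ\phi_t$, for every $t\in\mathbb R$.*

c) *If $A^j_\nu$ has symbol $F^j$ for $j=1,\dots,k$, then for all real $t_j$,*

$$\big\langle\alpha_{t_1}(A^1_\nu)\cdots\alpha_{t_k}(A^k_\nu)\big\rangle\to\int\prod_{j=1}^kF^j(\phi_{t_j}u)\,d\mu(u).$$

Part c) follows at once from a) and b).

## 5.2 Proof of the static convergence, Theorem 5.2a

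We use two classical facts. First, $\Gamma^0=\int|\Xi_u\rangle\langle\Xi_u|\,d\mu_0(u)$. Second, in the state $\Xi_u$ the particle positions form a Poisson process with intensity $|S_\nu u|^2/\nu$. Let $\mathbb P$ be the resulting joint law of $u\sim\mu_0$ and the positions.

**Lemma 5.3.** *As $\nu\to0$, the variables $\mathbb U-U(u)$ and $\int f\,d(\mathsf n-\varrho_\nu)-\int f\rho$, for smooth $f$, tend to zero in $L^2(\mathbb P)$. Moreover $\limsup\mathbb Ee^{-p\mathbb U}<\infty$ for every $p>0$.*

**Proof.** Let $\zeta=\mathsf n-|S_\nu u|^2$. Given $u$, this is $\nu$ times a compensated Poisson measure. We have $\mathsf n-\varrho_\nu=\rho_\nu+\zeta$, and so

$$\mathbb U=U_\nu+\int\Phi_\nu\,d\zeta+\frac12\iint_{x\neq y}V\,d\zeta\,d\zeta .$$

The last term has second moment $O(\nu^2\|V\|_2^2\sup_xG_\nu(x,x)^2)=O(\nu)$.

For bounded $f$ and $j\ge2$, the $j$-th conditional cumulant of $\int f\,d\zeta$ is $\nu^{j-1}\int f^j|S_\nu u|^2$. Its absolute value is at most

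$$\big(\nu^{1/2}\|S_\nu u\|_2^2\big)\big(\nu^{1/4}\|f\|_\infty\big)^j.$$

The first factor has bounded moments. With Lemma 2.3 we get, for every $q<\infty$,

$$\Big\|\int\Phi_\nu\,d\zeta\Big\|_{L^q(\mathbb P)}\lesssim_q\nu^{1/4}, \tag{5.2}$$

and the same bound for a fixed smooth $f$. This proves the first assertion.

For the second, split $V=V_1+V_2$ with $V_2=\int_0^\nu p_\tau\vartheta\,d\tau$. Then $V_2\ge0$ and $\|V_2\|_1\lesssim\nu$. For small $\nu$, the potential $V_1$ has the form (1.2), and $V_1(0)\lesssim\nu^{-1/2}$. Put $\mathsf m=1+\nu^{1/2}\mathsf n(\mathbb T^3)$. Every exponential moment of $\mathsf m$ stays bounded as $\nu\to0$, since

$$\mathbb Ee^{p\mathsf m}=e^p\det\big(1-\nu^{-1}(e^{p\nu^{3/2}}-1)G_\nu\big)^{-1}.$$

Dropping the nonnegative pair sum, we see that $V_2$ contributes at least $-C\mathsf m$ to (5.1). For $V_1$, restoring the diagonal $x=y$ also costs at most $C\mathsf m$. Since $\hat V_1\ge0$, the full quadratic form satisfies

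$$\tfrac12\langle\rho_\nu+\zeta,V_1*(\rho_\nu+\zeta)\rangle\ge\max\Big(0,\ \tfrac12\langle\rho_\nu,V_1*\rho_\nu\rangle+\int V_1*\rho_\nu\,d\zeta\Big).$$

Let $U^1_\nu$ and $\Phi^1_\nu$ be the objects of Section 2.2 for $V_1$. By Lemma 2.3,

$$\mathbb U\ge\max\Big(-C\log\frac1\nu,\ U^1_\nu+\int\Phi^1_\nu\,d\zeta\Big)-C\mathsf m .$$

On the event $|\int\Phi^1_\nu\,d\zeta|\le1$, use the second bound and Lemma 2.3. By (5.2) for $V_1$, the complement has probability smaller than every power of $\nu$, and there we use the first bound. □

The zero mode of $V_1$ in this proof also gives $\mathbb U\ge c\nu^2n^2-C_\nu$ on the $n$-particle sector. So $\mathbb H_\nu$ is bounded below, and both $\mathbb H_\nu$ and the particle number have finite expectation in $\Gamma_\nu$.

**Proof of Theorem 5.2a.** By Lemma 2.1, $e^{-\tau\mathbb H^0}$ is conjugate on each sector to a diffusion semigroup, up to a scalar factor. Its bridges define a stationary process of particle configurations $(\mathbf x_\tau)_{\tau\in\mathbb R/\mathbb Z}$. The finite-dimensional densities of this process are the cyclic products of the kernels of $e^{-\tau\mathbb H^0}$, divided by $\mathcal Z^0$. Each $\mathbf x_\tau$ has the law of the positions under $\mathbb P$.

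We first show that $\mathbb U$ is asymptotically constant along this process. Let $f$ be smooth and real. Let $\lambda_j$ and $g_j$ be the eigenvalues of $H$ and $G_\nu$, and let $f_{jk}$ be the matrix of $f$ in the eigenbasis. By Wick's rule, the covariance of $\int f\,d\mathsf n$ at times $0$ and $\tau\in[0,1]$ is

$$\sum_{j,k}|f_{jk}|^2g_j(g_k+\nu)e^{\tau\nu(\lambda_j-\lambda_k)} .$$

By Fatou's lemma, its lower limit is at least $\sum|f_{jk}|^2/(\lambda_j\lambda_k)$. By Lemma 5.3, this is also the limit of the variance. So the increment of $\int f\,d\mathsf n$ between the two times tends to zero in $L^2$.

By the Poincaré inequality and the $\mathcal C^{9/10}$ bound in Lemma 2.3, truncating the Fourier series of $V$ changes $U$ by a small amount in $L^2$. Hence, by Lemma 5.3, $\mathbb U$ is within $\varepsilon+o(1)$ in $L^2$ of a fixed polynomial in finitely many variables $\int f\,d(\mathsf n-\varrho_\nu)$. It follows that $\mathbb U(\mathbf x_\tau)-\mathbb U(\mathbf x_0)\to0$ in probability. Being bounded in $L^2$, it also tends to zero in $L^1$.

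The Feynman–Kac formula and Jensen's inequality give

$$\frac1{\mathcal Z^0}\big\|e^{-\mathbb H_\nu/2}-e^{-\mathbb U/2}e^{-\mathbb H^0/2}\big\|_{\rm HS}^2\le\mathbb E\Big|e^{-\int_0^{1/2}\mathbb U(\mathbf x_\tau)d\tau}-e^{-\mathbb U(\mathbf x_0)/2}\Big|^2.$$

The right side tends to zero, because both exponentials are bounded in $L^4$ by Lemma 5.3. Thus $e^{-\mathbb H_\nu}/\mathcal Z^0$ is within $o(1)$ in trace norm of

$$e^{-\mathbb U/2}\Gamma^0e^{-\mathbb U/2}=\int|e^{-\mathbb U/2}\Xi_u\rangle\langle e^{-\mathbb U/2}\Xi_u|\,d\mu_0(u).$$

Finally, again by Lemma 5.3,

$$\int\|(e^{-\mathbb U/2}-e^{-U(u)/2})\Xi_u\|^2d\mu_0=\mathbb E|e^{-\mathbb U/2}-e^{-U/2}|^2\to0 .$$

This proves both claims. □

## 5.3 Proof of the dynamical convergence, Theorem 5.2b

We first treat the unbounded observables that occur in (4.6). Define $\gamma_\nu$ by $\langle h,\gamma_\nu h\rangle=\nu\langle a^*(h)a(h)\rangle$.

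**Lemma 5.4.** *We have $\gamma_\nu\to\gamma$ weakly in the Hilbert–Schmidt class. For $h\in E_\infty$,*

$$\Big\langle\int V*|h|^2\,d(\mathsf n-\varrho_\nu)\Big\rangle\to\int\langle|h|^2,\Phi\rangle\,d\mu .$$

**Proof.** By the Feynman–Kac formula and Jensen's inequality, we have the inequality of kernels

$$0\le e^{-\mathbb H_\nu}\le\int_0^1e^{-\tau\mathbb H^0}e^{-\mathbb U}e^{-(1-\tau)\mathbb H^0}d\tau .$$

For symmetric $A$ and $A'$, the Cauchy–Schwarz inequality in an eigenbasis of $\Gamma^0$ gives

$$|\operatorname{Tr}(A(\Gamma^0)^\tau A'(\Gamma^0)^{1-\tau})|^2\le\operatorname{Tr}(A^2\Gamma^0)\operatorname{Tr}(A'^2\Gamma^0).$$

Let $A$ be symmetric and positivity preserving, and let it act boundedly on each sector. Taking $A'=e^{-\mathbb U}$, and using Lemma 5.3 and Theorem 5.2a, we obtain

$$\langle A\rangle\lesssim\operatorname{Tr}(A^2\Gamma^0)^{1/2}. \tag{5.3}$$

Take $A=\nu\sum_j\mathsf K_{x_j}$, where $\mathsf K$ has a nonnegative symmetric kernel. By Wick's rule, the right side of (5.3) is $O(\|\mathsf K\|_{\rm HS})$. Since $\gamma_\nu$ has a nonnegative kernel, it is bounded in Hilbert–Schmidt norm.

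Next take $A=(\nu a^*(|h|)a(|h|))^2$. Since $\Gamma_\nu$ has a nonnegative kernel, this also bounds $\langle(\nu a^*(h)a(h))^2\rangle$, and hence the fourth moment of the field $\sqrt\nu(a(h)+a^*(h))$. By Theorem 5.2a, the field converges in law to $2\operatorname{Re}\langle h,u\rangle$. So its second moment converges. Both $\Gamma_\nu$ and $\mu$ are gauge invariant, so this says that $\langle h,\gamma_\nu h\rangle\to\langle h,\gamma h\rangle$. The first claim follows.

For the second claim, call the observable $O_\nu$. It equals $\langle|h|^2,\Phi_\nu\rangle+\int V*|h|^2d\zeta$, so $O_\nu-\langle|h|^2,\Phi\rangle\to0$ in $L^2(\mathbb P)$. By Theorem 5.2a, its law in the state $\Gamma_\nu$ converges to the law of $\langle|h|^2,\Phi\rangle$ under $\mu$. Uniform integrability follows from (5.3) with $A=|O_\nu|\mathbf 1(|O_\nu|>M)$. □

**Proof of Theorem 5.2b.** Choose a joint eigenbasis of $\mathbb H_\nu$ and the particle number. Let $\epsilon_j$ and $\pi_j$ be the eigenvalues of $\mathbb H_\nu$ and $\Gamma_\nu$. Let $\mathcal K_\nu$ be the Hilbert space of matrices with the Duhamel inner product

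$$(A',A)_\nu=\sum_{j,k}\overline{A'_{jk}}A_{jk}\,\frac{\pi_k-\pi_j}{\epsilon_j-\epsilon_k},$$

where the fraction is $\pi_j$ if $\epsilon_j=\epsilon_k$. The group $\alpha_t$ is unitary on $\mathcal K_\nu$. Its generator $\mathcal A_\nu$ multiplies $A_{jk}$ by $i(\epsilon_j-\epsilon_k)/\nu$.

Since $1\le\frac x2\coth\frac x2\le1+\frac{x^2}{12}$, we have

$$\|A\|_\nu^2\le\tfrac12\langle A^*A+AA^*\rangle\le\|A\|_\nu^2+\tfrac{\nu^2}{12}\|\mathcal A_\nu A\|_\nu^2. \tag{5.4}$$

For unitary $\mathsf W$ and bounded $A'$, the definition also gives

$$\|\mathcal A_\nu\mathsf W\|_\nu^2=\nu^{-2}\langle\mathsf W^*\mathbb H_\nu\mathsf W+\mathsf W\mathbb H_\nu\mathsf W^*-2\mathbb H_\nu\rangle,\qquad(A',\mathcal A_\nu\mathsf W)_\nu=\frac i\nu\langle[A'^*,\mathsf W]\rangle. \tag{5.5}$$

The first identity is meant in the sense of forms, and the second holds whenever the first expression is finite.

Define $J_\nu F_h=\mathsf W_\nu(h)$ and extend linearly. We check (4.8). Its first part follows from (5.4) and Theorem 5.2a.

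Conjugation by $\mathsf W_\nu(\pm h)$ shifts $\sqrt\nu\,a_x$ by $\pm i\nu h(x)$. These operators preserve the form domain of $(n+1)\mathbb H^0$. This domain contains the eigenbasis, and on it $\mathbb H_\nu$ is a normal ordered quartic form. In the second difference in (5.5), the terms that are odd in $h$ cancel. The terms $aa$ and $a^*a^*$ have expectation zero. What remains is

$$\|\mathcal A_\nu\mathsf W_\nu(h)\|_\nu^2=2\langle h,Hh\rangle+2\Big\langle\int V*|h|^2d(\mathsf n-\varrho_\nu)\Big\rangle+2\operatorname{Tr}(\mathsf K_h\gamma_\nu)+\nu^2\langle|h|^2,V*|h|^2\rangle .$$

By Lemma 5.4 and (4.6), this tends to $\|\mathcal LF_h\|^2$. By the Weyl relations, Theorem 5.2a and (4.5),

$$(\mathsf W_\nu(k),\mathcal A_\nu\mathsf W_\nu(h))_\nu=-\frac2\nu\sin(\nu\operatorname{Im}\langle k,h\rangle)\,\langle\mathsf W_\nu(h-k)\rangle\to\int\bar F_k\,\mathcal LF_h\,d\mu .$$

Expanding the square now gives the second part of (4.8).

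Put $|||A|||=\langle A^*A\rangle^{1/2}$. This norm is invariant under $\alpha_t$. For $F',F''\in\mathcal D$, the quantity $\|\mathcal A_\nu(\alpha_t(J_\nu F')-J_\nu F'')\|_\nu$ stays bounded. So Lemma 4.3, Theorem 4.4b and (5.4) give

$$\limsup|||\alpha_t(J_\nu F')-J_\nu F''|||\le\sqrt2\,\|F'\circ\phi_t-F''\|. \tag{5.6}$$

By Theorem 5.2a, every uniformly bounded family satisfies

$$|||A_\nu|||^2=\int\|A_\nu\Xi_u\|^2d\mu+o(1). \tag{5.7}$$

Let $A_\nu$ have symbol $F$. Choose $F',F''\in\mathcal D$ within $\varepsilon$ of $F$ and $F\circ\phi_t$ in $L^2(\mu)$. By (5.7), $\limsup|||A_\nu-J_\nu F'|||\le\varepsilon$. With (5.6), this gives

$$\limsup|||\alpha_t(A_\nu)-J_\nu F''|||\le4\varepsilon.$$

Since $J_\nu F''$ has symbol $F''$, a second use of (5.7) gives

$$\limsup\int\|(\alpha_t(A_\nu)-F(\phi_tu))\Xi_u\|^2d\mu\le25\varepsilon^2 .$$

As $\varepsilon$ is arbitrary, the proof is complete. □

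# Appendix A   Analytic and Gaussian Tools

**The interaction.** For $K\ge2$ we have $\|\Delta_Kp_\tau\|_1\lesssim e^{-c\tau K^2}$. Together with Bernstein's inequality and Mikhlin's theorem, this shows that every $V$ of the form (1.2) satisfies

$$0\le\hat V(k)\lesssim\langle k\rangle^{-2},\qquad\|\Delta_KV\|_p\lesssim K^{1-3/p},\qquad\|V*f\|_{1,4}\lesssim\|f\|_{W^{-1,4}}\lesssim\|f\|_2. \tag{A.1}$$

In particular $V\in L^p$ for $p<3$.

**Metric entropy** ([ET96, Section 3.3]). For $0<\varepsilon\le1$, the unit ball of $W^{1,4}(\mathbb T^3)$ can be covered by

$$\exp(C\varepsilon^{-3})\ \text{ balls of radius }\varepsilon\text{ in }B^0_{\infty,1}. \tag{A.2}$$

This is the bound $e_k\lesssim k^{-1/3}$ for the entropy numbers of the embedding $B^1_{4,\infty}\hookrightarrow B^0_{\infty,1}$.

**Gaussian inequalities.** If $\Omega\subset E_\Lambda$ has Gaussian measure at least $\frac12$, Borell's inequality [Bor75] gives

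$$\mu_0\big(\operatorname{dist}_{\mathcal H^1}(\Pi u,\Omega)>r\big)\le e^{-r^2}. \tag{A.3}$$

This implies concentration for functions that are Lipschitz in $\mathcal H^1$. The Poincaré inequality reads $\operatorname{Var}F\le2\mathbb E\|\bar\partial F\|^2_{\mathcal H^{-1}}$. Hypercontractivity states that a Gaussian polynomial of degree $n$ satisfies $\|F\|_{L^p}\le p^{n/2}\|F\|_{L^2}$ for $p\ge2$. For $n=2$ this gives exponential tails.

# Appendix B   Proof of Proposition 2.2

Put $q_t(x)=e^{-tH}(x,x)$, so that $G_\nu(x,x)=\nu\sum_{n\ge1}q_{n\nu}(x)$. The map $t\mapsto q_t\in L^\infty$ is continuous and decays exponentially. By dominated convergence, it suffices to show that, almost surely,

$$\Big\|q_t-\int q_t\Big\|_{\mathcal C^{\kappa-1}}\lesssim t^{\kappa-1},\qquad0<t\le1. \tag{B.1}$$

By (2.4), $|\partial_tq_t|\lesssim t^{-5/2}$. So, for $\kappa\le\frac12$, it is enough to consider $t=1/j$ with $j\in\mathbb N$.

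*Step 1: the leading term.* Fix $x$ and set

$$\mathsf a=\frac{\psi^2}{\psi(x)^2},\qquad f(\tau,y)=e^{m\tau}\frac{\psi(x)}{\psi(y)}e^{-\tau H}(y,x),\qquad P(\tau,y)=p_{t-\tau}(y-x).$$

Then $\mathsf a\,\partial_\tau f=\operatorname{div}(\mathsf a\nabla f)$. Differentiating $\int\mathsf afP\,dy$ in $\tau$ gives

$$e^{mt}q_t(x)-p_t(0)=-\int_0^t\!\!\int(\mathsf a-1)(\nabla f\cdot\nabla P+f\Delta P)\,dy\,d\tau .$$

We have $|\mathsf a-1|\lesssim|y-x|^\alpha$. Splitting the time integral at $t/2$ and using (2.4), we find

$$q_t(x)=(4\pi t)^{-3/2}+O(t^{(\alpha-3)/2}).$$

*Step 2: localization.* Let $r=t^{1/2-\varepsilon}$ with $\varepsilon>0$ small. Let $k_t(x)$ be the value at $(x,x)$ of the Dirichlet heat kernel of $H_\xi$ in the ball $B(x,r)$.

By (2.1), this Dirichlet operator is the resolvent limit of the mollified Dirichlet operators. Hence $k_t$ is a stationary random field, and $k_t(x)$ depends only on the noise in $B(x,2r)$. The strong Markov property and (2.4) give

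$$q_t=e^{-ct}k_t+O(1),\qquad c=m-\inf\operatorname{spec}H_\xi .$$

Let $\tilde k_t$ be $k_t-(4\pi t)^{-3/2}$, truncated at the deterministic levels $\pm t^{\alpha/3-3/2}$. By Step 1, almost surely the truncation has no effect for small $t$. The expectation of $\tilde k_t(x)$ over the noise does not depend on $x$.

*Step 3: independence.* Divide the torus into cubes of side comparable to $r$. Group the cubes into a bounded number of classes, so that the restrictions of $\tilde k_t$ to the cubes of one class are independent. By Hoeffding's inequality,

$$\big\|\Delta_K(\tilde k_t-\mathbb E\tilde k_t)(x)\big\|_{L^p(d\xi)}\lesssim_pt^{\alpha/3-3/2}\min(1,Kr)^{3/2}.$$

By Bernstein's inequality, $\|\tilde k_t-\mathbb E\tilde k_t\|_{\mathcal C^{\kappa-1}}$ therefore has $L^p$ norm

$$O\big(t^{\alpha/3-3/2}\,r^{1-\kappa-3/p}\big).$$

For small $\varepsilon$ and $\kappa$, and large $p$, this is $O(t^{2\kappa-1})$. Taking $p>1/\kappa$, the Borel–Cantelli lemma along $t=1/j$ proves (B.1). □
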